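# Global well-posedness of the mass-critical nonlinear Schrödinger equation on every flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass-critical NLS on any flat torus, of any dimension, is globally well-posed in $H^s$ for every $0<s<1$, with polynomial growth of the $H^s$ norm. The data are arbitrary in the defocusing case, and have mass below that of the ground state in the focusing case. We also prove that the critical Strichartz estimate holds without loss on time intervals of length $N^{-\varepsilon}$, for every $\varepsilon>0$.

## 1. Introduction

Let $M=\mathbb R^d/\Lambda$, where $d\ge1$ and $\Lambda$ is any lattice. Put $a=4/d$ and $p=2+a$, and consider
$$i\partial_tu+\Delta u=F(u),\qquad F(u)=\mu|u|^{a}u,\qquad \mu=\pm1.\tag{1}$$
Let $m_*=\infty$ if $\mu=1$. If $\mu=-1$, let $m_*$ be the mass (squared $L^2$ norm) of the Euclidean ground state.

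Hani [H] proved that the defocusing cubic equation on any closed surface is globally well-posed for $s>2/3$, matching the range then known on $\mathbb T^2$ [B3, DPST]. The question behind this work is whether large solutions on a compact manifold are global at every regularity where a local theory exists. We answer it for all flat tori.

**Theorem 1.** *Let $0<s<1$, $u_0\in H^s(M)$ and $\|u_0\|_2^2<m_*$. Then (1) has a global solution $u\in C(\mathbb R;H^s)$ with $u(0)=u_0$. It is unique in the class of Proposition 11 and depends continuously on $u_0$ on compact time intervals. For every $\varepsilon>0$,*
$$\|u(t)\|_{H^s}\le C(u_0,s,\varepsilon)\,(1+|t|)^{(1-s)\max(1,d/4)+\varepsilon}.$$

By Bieberbach's theorem and uniqueness, the defocusing statement passes to every closed flat manifold.

**Theorem 2.** *For every $\varepsilon>0$ and $N\ge1$,*
$$\|e^{it\Delta}P_{\le N}f\|_{L^p([0,N^{-\varepsilon}]\times M)}\le C_\varepsilon\|f\|_{L^2(M)}.$$

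### Previous results

- On $\mathbb R^d$, Dodson [D1] proved global well-posedness and scattering in $L^2$ for mass below $m_*$.
- On the square torus $\mathbb T^2$, Herr and Kwak reached $s>0$, first for small mass [HK1] and then for all mass below $m_*$ [HK2]. They use incidence geometry and inverse theorems for Gowers norms. They also show that uniform continuity of the flow fails at the scaling exponent $s=0$.
- On the circle, Skouloudis and Yu [SY] reached $s>0$ for small mass, and Dodson [D2] reached $s>1/3$ for large data. The general case is listed as open in [DFGGL].
- On irrational two-dimensional tori, the best range I know of is Schippa's $s>3/5$ [S]. For $d\ge3$ I know of no global result covering all $s>0$, even for small mass.
- Lossless critical Strichartz estimates were known for times $N^{-1}$ on closed manifolds [BGT], and for times $N^{-\delta_d}$, with a fixed $\delta_d\in(0,1)$, on rectangular tori [Q]. Logarithmic times were known on the circle [SY] and the square $\mathbb T^2$ [HK1]. On rectangular two-dimensional tori, [WX] gives a logarithmic loss for unit time.

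Thus Theorem 1 settles the large-data quintic problem on the circle, the cubic problem on irrational tori, and all higher dimensions. It also gives a short proof of the global result of [HK2], with a polynomial bound. We do not treat curved metrics.

### Method

As in [H] and [SY], we combine short-time estimates with an almost conservation law in the spirit of the I-method [CKSTT].

1. By induction on scales, we show that for times $N^{-\varepsilon}$ a linear solution is close in $L^p$ to a sum of boundedly many Euclidean bubbles. Decoupling is applied only to an error term, which absorbs its loss.
2. This transfers Dodson's spacetime bound to such intervals. Frames and extinction come from Ionescu–Pausader [IP]. The use of weak limits in place of stability theory follows Kwak [K]; see also [HK2].
3. We replace the I-operator by the symplectic pairing of $u(t)$ with $u(t-h)$. After one correction, its flux is of order higher than two in the time increment, as in Onsager-type arguments [CET]. No multilinear analysis is needed, so the nonlinearity need not be a polynomial. Modified energies built from time derivatives appear at high regularity in [PTV].

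## 2. Notation and quoted results

Functions on $M$ are identified with periodic functions, and $\langle f,g\rangle=\int f\bar g$. Fourier coefficients are normalized so that $\|f\|_2^2=\sum_k|\hat f(k)|^2$; their support is the *spectrum*. The smooth projection $P_{\le N}$ has symbol equal to $1$ for $|k|\le N/2$ and to $0$ for $|k|\ge N$. Its dyadic pieces are $P_K$, with $P_1=P_{\le1}$. For $I\subset\mathbb R$ write
$$\|v\|_I=\|v\|_{L^p(I\times M)}.$$
Constants may depend on $M$. Besides the Euclidean Strichartz and local theory and the Christ–Kiselev lemma [CK], we use the following four results.

**(A) Decoupling [BD].** Partition a cube of side $S\sigma$ into cubes $Q$ of side $\sigma$. If $v_Q\in L^p(\mathbb R\times M)$ has spacetime Fourier support in $\{(\omega,k):k\in2Q,\ |\omega+|k|^2|\le\sigma^2\}$, then for every $\delta>0$
$$\Big\|\sum v_Q\Big\|_p\lesssim_\delta S^\delta\Big(\sum\|v_Q\|_p^2\Big)^{1/2}.$$
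This periodic form follows from the Euclidean one on multiplying by a wide band-limited spatial cutoff. In particular, $\|e^{it\Delta}f\|_{[-1,1]}\lesssim_\delta K^\delta\|f\|_2$ if the spectrum of $f$ lies in a cube of side $K\ge1$.

**(B) Refined Strichartz inequality.** There is $\theta>0$ such that on $\mathbb R^d$
$$\|e^{it\Delta}\phi\|_{L^p(\mathbb R^{1+d})}\lesssim\|\phi\|_2^{1-\theta}\Big(\sup_Q|Q|^{-1/2}\|e^{it\Delta}\phi_Q\|_{L^\infty_{t,x}}\Big)^\theta,$$
where $Q$ runs over dyadic cubes and $\widehat{\phi_Q}=1_Q\hat\phi$. This follows from [KV, Proposition 4.24] by Hölder's inequality; see also [B2, BV].

**(C) Dodson's theorem [D1].** For $m<m_*$, every solution $U\in C_tL^2\cap L^p_{t,x}$ of (1) on an interval times $\mathbb R^d$, with mass at most $m$, satisfies $\|U\|_{L^p_{t,x}}\le C(m)\|U(t)\|_2$.

**(D) Weinstein's inequality [W].** With the focusing value of $m_*$, we have $\frac2p\|\phi\|_p^p\le(\|\phi\|_2^2/m_*)^{a/2}\|\nabla\phi\|_2^2$ on $\mathbb R^d$.

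We also record three elementary bounds. For Schwartz $\psi$,
$$|e^{i\tau\Delta}\psi(y)|\le C_\psi\langle\tau\rangle^{-d/2}(1+|y|/\langle\tau\rangle)^{-d-1},\tag{2}$$
where $C_\psi$ is a Schwartz seminorm. Hence, for $\rho\ge1$,
$$\sum_{\lambda\in\Lambda}|e^{i\tau\Delta}\psi(y+\rho\lambda)|\lesssim C_\psi\big(\langle\tau\rangle^{-d/2}+(\langle\tau\rangle/\rho^2)^{d/2}\big).\tag{3}$$
Finally, $|\sum w_j|\le\max|w_j|+\sum_{j\ne j'}|w_jw_{j'}|^{1/2}$ gives
$$\Big\|\sum w_j\Big\|_p\le\Big(\sum\|w_j\|_p^p\Big)^{1/p}+\sum_{j\ne j'}\|w_jw_{j'}\|_{p/2}^{1/2}.\tag{4}$$

## 3. The structure of linear solutions

A *frame* $g=(\rho,\xi,t_0,x_0)\in(0,\infty)\times\mathbb R^d\times\mathbb R\times\mathbb R^d$ acts on functions on $\mathbb R^{1+d}$ by
$$g\Psi(t,x)=\rho^{d/2}e^{i(\xi\cdot x-|\xi|^2t)}\,\Psi\big(\rho^2(t-t_0),\ \rho(x-x_0-2\xi(t-t_0))\big).$$
Up to constant phases, frames form a group of isometries of $L^p$. They preserve both (1) and the linear equation. Write $[v](t,x)=\sum_{\lambda\in\Lambda}v(t,x+\lambda)$, and define the box
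$$B_R(g)=\{(t,x)\in\mathbb R\times M:\ |t-t_0|\le R\rho^{-2},\ \operatorname{dist}(x,x_0+2\xi(t-t_0))\le R\rho^{-1}\}.$$

Let $\mathcal K$ be the set of functions $1_\Omega\varphi$, where $\Omega\subset\{|\tau|\le1,|y|\le1\}$ is convex and $\|\varphi\|_{C^1(\mathbb R^{1+d})}\le1$. It is precompact in $L^p$ by the Arzelà–Ascoli and Blaschke theorems.

An *atom* is a function $[g\Psi]$ with $\Psi\in\mathcal K$. If $\rho\ge1$, it is bounded by $C\rho^{d/2}1_{B_1(g)}$, so its $L^p$ norm is $O(1)$. The restriction of an atom to a time interval is an atom. Below, "within $\gamma$" always refers to the spacetime $L^p$ norm.

**Theorem 3.** *Let $0<\varepsilon\le1$ and $\gamma>0$. There are $L$ and $N_0$ with the following property. If $N\ge N_0$, $|I|\le N^{-\varepsilon}$, $\|f\|_2\le1$, and $f$ has spectrum in $|k|\le N$, then $1_Ie^{it\Delta}f$ is within $\gamma$ of a sum of at most $L$ atoms with $\rho\ge N^{\varepsilon/5}$ and $\rho+|\xi|\le N^2$.*

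Taking $\gamma=1$ gives Theorem 2, the case of bounded $N$ being trivial.

**Lemma 4.** *If $1\le\rho'\le\rho$ and $R\ge1$, then*
$$(\rho\rho')^{\frac{d+2}2}|B_R(g)\cap B_R(g')|\lesssim R^{d+2}\min\Big\{\Big(\frac{\rho'}\rho\Big)^{\frac{d+2}2},\ \frac\rho{|\xi-\xi'|}+\frac1\rho\Big\}.$$

*Proof.* The first bound follows from $|B_R(g)|\lesssim R^{d+1}\rho^{-d-2}$.

The centers of the boxes move with relative speed $v=2|\xi-\xi'|$. During any time span of length $1/v$, they are within $2R/\rho'$ of each other for time $O(R/(\rho'v))$. So the boxes meet for total time $O(R^2\rho'^{-1}(v^{-1}+\rho^{-2}))$. Each spatial section has measure $O((R/\rho)^d)$. This gives the second bound. ∎

**Lemma 5.** *Suppose $\|\phi\|_{L^2(\mathbb R^d)}\le1$, $\hat\phi$ is supported in $|\xi-\xi_0|\le\sigma$, and $0<\gamma\le\frac12$. Then $e^{it\Delta}\phi$ is within $\gamma$ of a sum of at most $\gamma^{-C}$ functions $g\Psi$, with $\Psi\in\mathcal K$ and $\rho+|\xi-\xi_0|\le C\sigma$.*

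*Proof.* This is Bourgain's greedy extraction [B2]. By symmetry, assume that $\hat\phi$ is supported in $[0,1]^d$. In (B) we may then restrict to $Q\subset[0,1]^d$.

The number $|Q|^{-1/2}e^{it_0\Delta}\phi_Q(x_0)$ is a fixed multiple of $\langle\phi,e\rangle$, where $e$ is a unit vector with Fourier support in $Q$. Up to a phase, $e^{it\Delta}e=g\Psi_0$. Here $\Psi_0=e^{i\tau\Delta}\mathcal F^{-1}1_{[0,1]^d}$, and $\rho,\xi$ are the side and a corner of $Q$.

If $\|e^{it\Delta}\phi\|_p>\gamma/2$, then (B) gives such an $e$ with $|\langle\phi,e\rangle|\gtrsim\gamma^{1/\theta}$. Replace $\phi$ by $\phi-\langle\phi,e\rangle e$ and repeat. The process stops after $O(\gamma^{-2/\theta})$ steps.

It remains to approximate $\Psi_0$ within $\eta$ by $O(\eta^{-C})$ translates of elements of $\mathcal K$. Mollify $1_{[0,1]^d}$ at scale $c\eta^2$; by Strichartz this changes $\Psi_0$ by at most $\eta/2$. By (2), the new function has norm at most $\eta/2$ outside a ball of radius $O(\eta^{-C})$. Its $C^1$ norm is $O(1)$, so a unit-scale partition of unity finishes the proof. ∎

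Now let $S$ be a large integer, and put
$$\kappa=40d,\qquad \ell=S^{-4\kappa}.$$
Let $\mathcal P(\sigma,\ell',C)$ denote the following statement.

> If $\|f\|_2\le1$, the spectrum of $f$ lies in a cube of side $\sigma$ and center $\xi_0$, $|I|\le\ell'$, and $S^{-1/C}\le\gamma\le\frac12$, then $1_Ie^{it\Delta}f$ is within $\gamma$ of a sum of at most $\gamma^{-C}$ atoms with $\rho\ge S^\kappa$ and $\rho+|\xi-\xi_0|\le C\sigma$.

With $\gamma=\frac12$, it implies $\|e^{it\Delta}f\|_I\lesssim_C1$.

**Lemma 6.** *There is $C$ such that $\mathcal P(\sigma,\min(\ell,1/\sigma),C)$ holds for all $\sigma\ge1$ and all large $S$.*

*Proof.* By a time translation and a Galilean transformation of $M$, assume $I\subset[0,1/\sigma]$ and $|\xi_0|\lesssim1$. Choose a Schwartz function $\chi$ with compact Fourier support and $\sum_\lambda\chi(x+\lambda)=1$. Let $U=e^{it\Delta}(\chi f)$ on $\mathbb R^d$.

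Commuting $x$ with the flow gives $x^\alpha U=\sum_{j\le|\alpha|}t^je^{it\Delta}\phi_{\alpha,j}$ with $\|\phi_{\alpha,j}\|_2\lesssim\sigma^j$. Hence $\|\langle x\rangle^{d+1}U\|_{L^p(I\times\mathbb R^d)}\lesssim1$. If $\Omega_0$ is a fundamental parallelepiped, then
$$1_Ie^{it\Delta}f=\sum_\lambda\big[1_{I\times(\Omega_0+\lambda)}U\big].$$
The terms with $|\lambda|>C/\gamma$ contribute at most $\gamma/3$. In the others, replace $U$ by the approximation from Lemma 5, with accuracy $c\gamma^{d+1}$.

The resulting pieces are atoms, because $I\times(\Omega_0+\lambda)$ is convex. There are at most $\gamma^{-C}\le S$ of them, and each has norm $O((\rho^2\ell)^{1/p})$. Those with $\rho<S^\kappa$ contribute $O(S^{1-2\kappa/p})\le\gamma/3$ and may be discarded. ∎

**Proposition 7.** *For every integer $n\ge0$ there is $C_n\geq 1$ such that $\mathcal P(S^n,\ell,C_n)$ holds for all sufficiently large $S$.*

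Theorem 3 follows by taking $S=\lfloor N^{\varepsilon/(4\kappa)}\rfloor$ and the least $n$ with $S^n\ge3N$. This $n$ is bounded in terms of $\varepsilon$.

*Proof.* For $n\le4\kappa$ this is Lemma 6. Assume the statement for some $n\ge4\kappa$, and put $\sigma=S^n$ and $\sigma'=S\sigma$. Constants may depend on $n$. We may assume $|I|=\ell$.

Let $f$ have spectrum in a cube of side $\sigma'$ and center $\xi_0$. Partition this cube into $S^d$ cubes $Q$ of side $\sigma$ and centers $\xi_Q$. Write $f=\sum f_Q$ accordingly, and let $u_Q=e^{it\Delta}f_Q$.

Let $\beta=\gamma^{C'}$, with $C'$ large. At most $\beta^{-2}$ cubes have $\|f_Q\|_2>\beta$. We approximate each of these $u_Q$ within $\gamma\beta^2/4$ by the induction hypothesis, which is allowed if $C_{n+1}$ is large. We split the other cubes into $O(1)$ separated families. It therefore suffices to approximate $u=e^{it\Delta}f$ within $c\gamma$ when
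$$\|f_Q\|_2\le\beta,\qquad |\xi_Q-\xi_{Q'}|\ge(2C_n+1)\sigma\quad(Q\ne Q')$$
for all the cubes that occur.

*Step 1: $u$ is small outside a thin set of times.* The hypothesis with accuracy $S^{-1/C_n}$ gives
$$1_Iu_Q=b_Q+r_Q,\qquad\|r_Q\|_p\le S^{-1/C_n}\|f_Q\|_2,$$
where $b_Q$ is $\|f_Q\|_2$ times a sum of at most $S$ atoms. Let $G_Q$ be the list of their frames. The hypothesis with accuracy $\frac12$ gives $\|u_Q\|_I\lesssim\|f_Q\|_2$, so $\|b_Q\|_p\lesssim\|f_Q\|_2$.

Fix a real $\zeta\in C_c^\infty((-1,1)^d)$ equal to $1$ on $[-\frac12,\frac12]^d$. Fix a Schwartz function $\vartheta\ge0$ that is positive on $[-1,1]$ and has Fourier support in $[-1,1]$. Let $\Pi_Q$ be the spacetime multiplier
$$\zeta\big((k-\xi_Q)/\sigma\big)\,\hat\vartheta\big((\omega+|k|^2)/\sigma^2\big).$$
Its kernel on $\mathbb R^{1+d}$ is $O_A\big(\sigma^{d+2}(1+\sigma^2|t|+\sigma|x-2t\xi_Q|)^{-A}\big)$ for every $A$. Moreover,
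$$\Pi_Q(1_Iu_Q)=\chi_I(t)u_Q,\qquad\chi_I=1_I*\sigma^2\vartheta(\sigma^2\cdot).$$
The function $\chi_I$ does not depend on $Q$, and $\chi_I\gtrsim1$ on $I$ because $\ell\ge\sigma^{-2}$. By (A),
$$\Big\|\sum\Pi_Qr_Q\Big\|_p\lesssim S^{-1/(2C_n)}.$$

Truncate the kernel of $\Pi_Q$ to $\sigma^2|t|+\sigma|x-2t\xi_Q|\le S$, and let $w_Q$ be its convolution with $b_Q$. Then $\sum\|\Pi_Qb_Q-w_Q\|_p\lesssim S^{-1}$ and $\|w_Q\|_p\lesssim\|f_Q\|_2$. Since $\rho+|\xi-\xi_Q|\le C_n\sigma$ for frames in $G_Q$,
$$|w_Q|\lesssim\sum_{g\in G_Q}\rho^{d/2}1_{B_{CS}(g)}.$$

Let $\mathcal T$ be the union of the time projections of those boxes with $\rho>\sigma S^{-\kappa}$. There are at most $S^{d+1}$ boxes in all, so
$$|\mathcal T|\lesssim S^{2\kappa+d+2}\sigma^{-2}.\tag{5}$$
Any two of the other frames that belong to different cubes have $|\xi-\xi'|\ge\sigma$ and scales in $[S^\kappa,\sigma S^{-\kappa}]$. For them, the left side in Lemma 4, with $R=CS$, is $O(S^{d+2-\kappa})$. Thus (4) gives
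$$\Big\|\sum w_Q\Big\|_{I\setminus\mathcal T}\lesssim\Big(\sum\|f_Q\|_2^p\Big)^{1/p}+S^{2d+2+(d+2-\kappa)/p}\lesssim\beta^{1-2/p}+S^{-1},$$
where we used $p\le6$. Therefore
$$\|u\|_{I\setminus\mathcal T}\lesssim\beta^{1-2/p}+S^{-1/(2C_n)}.\tag{6}$$

*Step 2: on $\mathcal T$, only a few short intervals matter.* Partition $I$ into consecutive intervals $J_i$ of length $1/\sigma'$. Let $P$ be the multiplier $\zeta((k-\xi_0)/\sigma')$.

By Poisson summation and (3), the kernel of $e^{it\Delta}P^2$ is $O((\sigma'^2\ell)^{d/2})$ for $1/\sigma'\le|t|\le\ell$. By interpolation with $L^2$, its $L^{p'}\to L^p$ norm is then $O((\sigma'^2\ell)^{2/p})$.

Let $G$ be supported in $(\mathcal T\cap I)\times M$. Expand the square below, using this bound for nonadjacent intervals and the dual Strichartz estimate from Lemma 6 for equal or adjacent ones:
$$\Big\|\int e^{-it\Delta}PG\,dt\Big\|_2^2\lesssim\sum_i\|1_{J_i}G\|_{p'}^2+(\sigma'^2\ell|\mathcal T|)^{2/p}\|G\|_{p'}^2.$$
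By (5), the last coefficient is $O(S^{-2})$.

Put $x_i=\|u\|_{\mathcal T\cap J_i}$. For a set of indices $\mathcal I$, put $Z^p=\sum_{i\in\mathcal I}x_i^p$. Take $G=|u|^{p-2}u$ on $\bigcup_{i\in\mathcal I}(\mathcal T\cap J_i)\times M$ and pair with $f$. This gives
$$Z^{2p}\lesssim Z^p\max_{\mathcal I}x_i^{p-2}+S^{-2}Z^{2p-2},\qquad\text{so}\qquad Z\lesssim\max_{\mathcal I}x_i^{1-2/p}+S^{-1}.$$

First take all indices. Since $x_i\lesssim1$, we get $\sum x_i^p\lesssim1$, so only $O(\beta^{-p})$ indices have $x_i>\beta$. Let $E$ be the union of the corresponding intervals. Next take the remaining indices and use (6):
$$\|u\|_{I\setminus E}\lesssim\beta^{1-2/p}+S^{-1/(2C_n)}.$$
This is at most $c\gamma/2$ once $C'$ and then $C_{n+1}$ are large. On each interval of $E$, apply Lemma 6 at scale $\sigma'$ with accuracy $c'\gamma\beta^p$. The total number of atoms is at most a fixed power of $1/\gamma$, which closes the induction. ∎

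By duality and the Christ–Kiselev lemma, Theorem 2 has the following consequence. If $(i\partial_t+\Delta)w=G$ on $I\ni t_0$ and $|I|\le N^{-\varepsilon}$, then
$$\big\|P_{\le N}\big(w-e^{i(t-t_0)\Delta}w(t_0)\big)\big\|_{L^\infty_tL^2_x\cap L^p(I\times M)}\lesssim_\varepsilon\|G\|_{L^{p'}(I\times M)}.\tag{7}$$

## 4. Large solutions on short intervals

**Proposition 8.** *Let $m<m_*$, $0<\varepsilon\le1$ and $A=C(m)m^{1/2}+1$. For all sufficiently large $N$ the following holds. Suppose that $|I|\le N^{-\varepsilon}$ and that $u\in C(I;L^2)\cap L^p(I\times M)$ solves (1), with*
$$\sup_I\|u(t)\|_2^2\le m,\qquad\|u-P_{\le N}u\|_I\le N^{-\varepsilon}.$$
*Then $\|u\|_I\le A$.*

Suppose not. After shrinking and translating the intervals, we have $N_n\to\infty$ and solutions $u_n$ on $I_n=[0,T_n]$ that satisfy the hypotheses and have $\|u_n\|_{I_n}=A$. We pass to subsequences freely.

A *frame sequence* is a sequence $g_n=(\rho_n,\xi_n,t_n,x_n)$ with $\rho_n\to\infty$, $t_n\to0$ and $\rho_n+|\xi_n|\le N_n^{O(1)}$. Two frame sequences are *equivalent* if
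$$\Big|\log\frac{\rho_n}{\rho_n'}\Big|+\frac{|\xi_n-\xi_n'|}{\rho_n}+\rho_n^2|t_n-t_n'|+\rho_n\operatorname{dist}_M\big(x_n',x_n+2\xi_n(t_n'-t_n)\big)$$
is bounded, and *orthogonal* if it tends to infinity. Equivalence means that $g_n^{-1}g_n'$ stays in a compact set after $x_n'$ is changed by a lattice vector. Such a change multiplies an atom by a constant phase.

A sequence $v_n$ supported in $I_n\times M$ is *tame* if, for every $\gamma>0$, it is eventually within $\gamma$ of a sum of a fixed number of atoms whose frames form frame sequences.

**Lemma 9.** *Let $v_n$ be tame. Along a subsequence there are at most countably many pairwise orthogonal frame sequences $g^\alpha_n$, and functions $V^\alpha\in L^p(\mathbb R^{1+d})$, such that*
$$(g_n^\alpha)^{-1}v_n\to V^\alpha\ \text{ in }L^r_{\rm loc}\text{ for all }r<p,\qquad\limsup_n\|v_n\|_p^p\le\sum_\alpha\|V^\alpha\|_p^p.$$

*Proof.* Choose sums of atoms $v_{n,l}$ within $1/l$ of $v_n$. By diagonalization, assume that any two of the frame sequences involved are equivalent or orthogonal. Pick one representative $g^\alpha$ of each class. Compactness of $\overline{\mathcal K}$ and of the relative frames gives, along a subsequence,
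$$v_{n,l}=\sum_\alpha[g_n^\alpha V_l^\alpha]+o(1)\quad\text{in }L^p.$$
For each $l$ the sum is finite, and each $V_l^\alpha$ is bounded with compact support.

For orthogonal frames and fixed $R$, the left side in Lemma 4 tends to zero. Indeed, either that lemma applies or the boxes are eventually disjoint. This has two consequences.

First, by (4), $\limsup_n\|v_{n,l}\|_p^p\le\sum_\alpha\|V_l^\alpha\|_p^p$.

Second, $(g_n^\alpha)^{-1}v_{n,l}\to V_l^\alpha$ in $L^{p/2}_{\rm loc}$. So $(g_n^\alpha)^{-1}v_n$ is Cauchy in $L^{p/2}_{\rm loc}$. It is also bounded in $L^p_{\rm loc}$, so it converges as stated to some $V^\alpha$.

Now fix $R$ and finitely many indices $\alpha$. Order the boxes $B_R(g_n^\alpha)$ by increasing $\rho$, and remove from each all the later ones. This makes them disjoint and removes a proportion $o(1)$ of each. Fatou's lemma, applied to $v_n-v_{n,l}$, gives $\sum_\alpha\|V^\alpha-V_l^\alpha\|_p^p\le l^{-p}$. Hence
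$$\limsup\|v_n\|_p\le\frac2l+\Big(\sum\|V^\alpha\|_p^p\Big)^{1/p}$$
for every $l$. ∎

For a frame sequence $g_n$ and a Schwartz function $\psi$, put $\psi_n=[g_n(e^{i\tau\Delta}\psi)]$. This is a linear solution on $M$, and $g_n^{-1}\psi_n\to e^{i\tau\Delta}\psi$ locally uniformly by (2). We may assume that the endpoints of $\rho_n^2(I_n-t_n)$ converge to $\tau_-\le\tau_+$ in $[-\infty,\infty]$.

**Lemma 10.**

*(i) The norms $\|\psi_n(0)\|_2$ are bounded by a Schwartz seminorm of $\psi$ and converge to $\|\psi\|_2$. If $\psi_n'$ is built from an orthogonal frame sequence, then $\langle\psi_n(0),\psi_n'(0)\rangle\to0$.*

*(ii) If $\hat\psi\in C_c^\infty$, then $\lim_{R\to\infty}\limsup_n\|\psi_n\|_{L^p((I_n\times M)\setminus B_R(g_n))}=0$.*

*Proof.* (i) Up to a factor of fixed modulus, the Fourier coefficients of $\psi_n(0)$ are
$$\rho_n^{-d/2}\hat\psi\big((k-\xi_n)/\rho_n\big)e^{it_n|k|^2-ik\cdot x_n}.$$
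So $\|\psi_n(0)\|_2^2$ is a Riemann sum for $\|\psi\|_2^2$, which proves the first assertion.

For the second, we may by density assume $\hat\psi,\hat\psi'\in C_c^\infty$. It is immediate from the formula if $|\log(\rho_n/\rho_n')|$ or $|\xi_n-\xi_n'|/\rho_n$ diverges. Otherwise Poisson summation bounds the inner product by
$$C\sum_\lambda|e^{i\tau_n\Delta}\phi_n(y_n+\rho_n\lambda)|,\qquad\tau_n=\rho_n^2(t_n'-t_n),\quad y_n=\rho_n\big(x_n'-x_n-2\xi_n(t_n'-t_n)\big),$$
where $\phi_n$ is bounded in the Schwartz space. If $|\tau_n|\to\infty$, use (3) and $t_n'-t_n\to0$. If $\tau_n$ is bounded, then $\operatorname{dist}(y_n,\rho_n\Lambda)\to\infty$, and we use (2).

(ii) By Theorem 3 with parameters $N_n^C$ and $\varepsilon/C$, the sequence $1_{I_n}\psi_n$ is tame. Apply Lemma 9 to any subsequence. By (i), the limit in any frame orthogonal to $g_n$ is zero. At most one of the frames is equivalent to $g_n$. Therefore
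$$\limsup_n\|\psi_n\|_{I_n}\le\|e^{i\tau\Delta}\psi\|_{L^p((\tau_-,\tau_+)\times\mathbb R^d)}.$$
The norm of $1_{I_n}\psi_n$ on $B_R(g_n)$ tends to the right side as $n\to\infty$ and then $R\to\infty$. Subtracting $p$-th powers proves (ii). ∎

*Proof of Proposition 8.* We first check that $1_{I_n}u_n$ is tame. Divide $I_n$ into $L$ intervals, on each of which $\int|u_n|^p=A^p/L$. By (7), on each of them $P_{\le N_n}u_n$ is within $O((A^p/L)^{(p-1)/p})$ of a linear solution. The $p$-th power of the total error is $O_A(L^{2-p})$, which is arbitrarily small. Now apply Theorem 3 to each linear solution.

Let $g^\alpha,V^\alpha$ be given by Lemma 9. By Lemma 10(i), along a subsequence there are $\phi^\alpha\in L^2(\mathbb R^d)$ with
$$\langle u_n(0),\psi_n^\alpha(0)\rangle\to\langle\phi^\alpha,\psi\rangle\quad\text{for all Schwartz }\psi,\qquad\sum_\alpha\|\phi^\alpha\|_2^2\le m.$$
The last bound is Bessel's inequality.

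Fix $\alpha$ and omit it from the notation. The function $V$ vanishes outside $(\tau_-,\tau_+)$. For $\tau$ in this interval put $t=t_n+\tau\rho_n^{-2}$. Then, for large $n$,
$$\langle(g_n^{-1}u_n)(\tau),e^{i\tau\Delta}\psi\rangle_{\mathbb R^d}=\langle u_n(t),\psi_n(t)\rangle_M=\langle u_n(0),\psi_n(0)\rangle_M-i\int_0^t\langle F(u_n),\psi_n\rangle_M\,dt'.$$
Let $\hat\psi\in C_c^\infty$. Since $\|F(u_n)\|_{p'}=A^{p-1}$, Lemma 10(ii) shows that the part of the integral outside $B_R(g_n)$ is negligible for large $R$. Inside the box we use the convergence in $L^{p-1}_{\rm loc}$. The right side therefore tends to $\langle U(\tau),e^{i\tau\Delta}\psi\rangle$, where
$$U(\tau)=e^{i\tau\Delta}\phi-i\int_{\tau_-}^\tau e^{i(\tau-\tau')\Delta}F(V(\tau'))\,d\tau'.$$

By Lemma 10(i) and the mass bound, this convergence extends to all Schwartz $\psi$, with uniform seminorm bounds. Hence $g_n^{-1}u_n\to U$ in distributions on $(\tau_-,\tau_+)\times\mathbb R^d$, and so $U=V$ there.

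Thus $V$ is a Euclidean solution of (1) in $C_tL^2\cap L^p$. Letting $\tau\downarrow\tau_-$ shows that its conserved mass is $\|\phi\|_2^2$. By Lemma 9 and (C),
$$A^p\le\sum_\alpha\|V^\alpha\|_p^p\le C(m)^p\sum_\alpha\|\phi^\alpha\|_2^p\le C(m)^pm^{p/2}.$$
This contradicts the definition of $A$. ∎

## 5. Local theory

For $d\le2$ the local theory is known from [B1, BD]. We give a proof for all $d$, using Bourgain's decomposition into cubes. See [KK] for the harder critical theory with nonpolynomial nonlinearities.

Fix $0<s<1$. Write $u^y(t,x)=u(t,x+y)$ and
$$\|u\|_{W(I)}=\|u\|_I+\sup_{0<|y|\le1}|y|^{-s/4}\|u^y-u\|_I.$$

**Proposition 11.** *There is $C$ with the following property. If $\|u_0\|_{H^s}\le R$ with $R\ge2$, then (1) has a solution on $I=[-R^{-C},R^{-C}]$ with*
$$\|u\|_{C(I;H^s)}\lesssim\|u_0\|_{H^s},\qquad\|u\|_{W(I)}\le1.$$
*It conserves mass and depends continuously on $u_0$. On any compact interval, solutions in $C_tH^s\cap W$ are unique.*

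*Proof.* For dyadic $K\ge1$ let $\|f\|_{E_K}^2=\sum_Q\|f_Q\|_p^2$, where $Q$ runs over the grid of frequency cubes of side $K$. Put $b=\min(a,1)$ and $\delta=bs/16$, and define
$$\|w\|_Y=\|w\|_{L^\infty_tL^2}+\sup_KK^{-\delta}\|w\|_{L^p_tE_K}.$$
By (A) and Minkowski's inequality, $\|e^{it\Delta}f\|_Y\lesssim\|f\|_2$. By duality and Christ–Kiselev, the Duhamel operator $\mathcal D$ satisfies
$$\|\mathcal DG\|_Y\lesssim K^\delta\|G\|_{L^{p'}_tE_K^*}\quad\text{for each }K.$$

If $V$ has spectrum in $|k|\le K$, each cube interacts through $V$ with $O(1)$ others. Hence
$$\Big|\int Vw\bar z\Big|+\Big|\int V\bar w\bar z\Big|\lesssim\|V\|_{p/a}\|w\|_{E_K}\|z\|_{E_K}.$$

Write $F(u)-F(v)=V_1(u-v)+V_2\overline{(u-v)}$, where $V_1,V_2$ are the averages of the first derivatives of $F$ along the segment from $v$ to $u$. We have $|F'(z)-F'(z')|\lesssim|z-z'|^b(|z|+|z'|)^{a-b}$. So
$$\|P_KV_j\|_{L^{p/a}(I\times M)}\lesssim K^{-4\delta}(\|u\|_W+\|v\|_W)^a.$$
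It follows that
$$\|\mathcal D(F(u)-F(v))\|_Y\lesssim\sum_{j,K}K^{2\delta}\|P_KV_j\|_{L^{p/a}}\|u-v\|_Y\lesssim(\|u\|_W+\|v\|_W)^a\|u-v\|_Y.\tag{8}$$

Define
$$\|u\|_{Y^s}^2=\|u\|_Y^2+\int_{|y|\le1}\|u^y-u\|_Y^2\,\frac{dy}{|y|^{d+2s}}.$$
With $L^2$ in place of $Y$, this expression is equivalent to the squared $H^s$ norm. Using (8) with $v=0$ and with $v=u^y$ gives $\|\mathcal DF(u)\|_{Y^s}\lesssim\|u\|_W^a\|u\|_{Y^s}$. The definition of $Y^s$ and Bernstein's inequality give
$$\|P_Ku\|_I\lesssim\min\big(K^{\delta-s},(|I|K^2)^{1/p}\big)\|u\|_{Y^s}.$$
Hence $\|u\|_W\lesssim|I|^c\|u\|_{Y^s}$ for some $c>0$.

The ball of radius $C\|u_0\|_{H^s}$ in $Y^s\cap C_tL^2$ is complete in the metric of $Y$. On the stated interval, the Duhamel map is a contraction of this ball. The resulting solutions satisfy $\|u-v\|_Y\lesssim\|u_0-v_0\|_2$, and in particular $\|u^y-u\|_Y\lesssim\|u_0^y-u_0\|_2$. Dominated convergence in $y$ then gives continuity in $H^s$, both in time and in the data.

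Any solution in $C_tH^s\cap W$ satisfies $\|P_KF(u)\|_{p'}\lesssim K^{-s/4}$, and so belongs to $Y$. The sum in (8) tends to zero as the interval shrinks, which proves uniqueness.

Finally, two solutions in $C_tL^2\cap L^p$ satisfy
$$\frac d{dt}\langle v,u\rangle=i\mu\int(|u|^a-|v|^a)\,v\bar u,\tag{9}$$
as one sees by applying $P_{\le N}$ and letting $N\to\infty$. Taking $v=u$ gives conservation of mass. ∎

## 6. Almost conservation and the proof of Theorem 1

For a solution $u$ and $h>0$, define
$$H_h(t)=\operatorname{Im}\langle u(t-h),u(t)\rangle-\mu\frac ap\int_{t-h}^t\!\int_M|u|^p.$$
For smooth solutions, $H_h/(2h)$ tends to the energy as $h\to0$. Put $q=\min(3,p)$, so that $q>2$.

**Lemma 12.** *With $v(t)=u(t-h)$,*
$$|H_h'(t)|\lesssim\int_M|u-v|^q(|u|+|v|)^{p-q}.$$

*Proof.* By (9), $H_h'=\mu\int\mathcal R(u,v)$, where
$$\mathcal R(z,z')=(|z|^a-|z'|^a)\operatorname{Re}(z\overline{z'})-\tfrac ap(|z|^p-|z'|^p).$$
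This function is homogeneous of degree $p$. For $|c|=1$ and $|e|\le\frac12$, the function $\mathcal R(c+e,c-e)$ is smooth and odd in $e$. Its linear term is $2a\operatorname{Re}(\bar ce)-2a\operatorname{Re}(\bar ce)=0$, so it is $O(|e|^3)$. For $|e|\ge|c|/2$ it is $O(|e|^p)$. ∎

*Proof of Theorem 1.* Let $m=\|u_0\|_2^2$, $T\ge1$ and $0<\varepsilon<(q-2)s/2$. For a small $h_0>0$, to be chosen, put
$$e_h(t)^2=\sum_k\min(1,h|k|^2)|\hat u(t,k)|^2,$$
$$X(t)^2=\int_0^{h_0}e_h(t)^2\frac{dh}{h^{1+s}}\sim\sum_k\min\big(h_0^{1-s}|k|^2,|k|^{2s}\big)|\hat u(t,k)|^2.$$
Comparing symbols gives, for $h\le h_0$,
$$e_h\lesssim h^{s/2}X,\qquad X\lesssim\|u\|_{H^s}\lesssim h_0^{-s(1-s)/2}(m^{1/2}+X).\tag{10}$$

Let $B$ be a large multiple of $1+\|u_0\|_{H^s}$. For small $h_0$, Proposition 11 gives $X\le B/2$ on $[-h_0,0]$. We make the bootstrap assumption that $u$ exists and satisfies $X\le B$ on $[-h_0,t_1]$, where $0\le t_1\le T$.

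Below, $0<h\le h_0$, and $h_0$ is small in terms of $B$. Constants may depend on $m,s,\varepsilon$, but not on $h,h_0,T$. They depend on $B$ only where indicated.

*Step 1: spacetime bounds.* By (10), $\|u(t)\|_{H^s}\le h_0^{-1}$. Proposition 11 then gives $\|u\|_{W(I)}\le h_0^{-C}$ for every $I\subset[-h_0,t_1]$ with $|I|\le1$. Hence there is $C_0=C_0(s,M)$ such that, with $N=h^{-C_0}$,
$$\|u-P_{\le N}u\|_{L^\infty_tL^2\cap L^p(I\times M)}\le h.$$

If $|I|\le h^\varepsilon=N^{-\varepsilon/C_0}$, Proposition 8 gives $\|u\|_I\le A$. On such an interval, let $w$ be either $u$ or, when $I\subset[0,t_1]$, the difference $u-u(\cdot-h)$. Then (7) gives, for $t_0\in I$,
$$\big\|w-e^{i(t-t_0)\Delta}P_{\le N}w(t_0)\big\|_{L^\infty_tL^2\cap L^p(I\times M)}\lesssim\|(i\partial_t+\Delta)w\|_{L^{p'}(I\times M)}+h.\tag{11}$$

*Step 2: intervals of length $h$.* Fix $t\in[0,t_1]$. Put $J=[t-h,t]$ and $u_{\rm lin}(t')=e^{i(t'-t)\Delta}P_{\le N}u(t)$.

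Split $u_{\rm lin}$ at $h|k|^2=1$. Apply $\|f\|_p^p\lesssim\|f\|_2^a\|f\|_{H^1}^2$ to the low frequencies and Theorem 2 to the high ones. This gives $\|u_{\rm lin}\|_J^p\lesssim e_h(t)^2+h$, which is small. A continuity argument using (11) now yields
$$\|u\|_J^p\lesssim e_h(t)^2+h\lesssim_Bh^s,\qquad\|u-u_{\rm lin}\|_{L^\infty_tL^2\cap L^p(J\times M)}\lesssim_Bh^{s(p-1)/p}\le h^{s/2}.\tag{12}$$
Since $\|(e^{\pm ih\Delta}-1)u(t)\|_2\le2e_h(t)$, it follows that
$$\|u(t)-u(t-h)\|_2\lesssim_Bh^{s/2}.\tag{13}$$

*Step 3: the flux.* Let $I\subset[0,t_1]$ with $|I|\le h^\varepsilon$. Put $v=u(\cdot-h)$ and $w=u-v$. Then $|(i\partial_t+\Delta)w|\lesssim(|u|+|v|)^a|w|$.

Since $\|u\|_I,\|v\|_I\le A$, we can split $I$ into $O(1)$ intervals on which both norms are small. On each of them, apply (11), (13) and Theorem 2, and absorb the nonlinear term. We obtain $\|w\|_I\lesssim_Bh^{s/2}$.

Now use Lemma 12 and Hölder's inequality, and sum over $O(Th^{-\varepsilon})$ such intervals:
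$$|H_h(t)-H_h(0)|\lesssim_BTh^{qs/2-\varepsilon}\qquad(0\le t\le t_1).$$
Define the modified energy
$$\mathcal E(t)=\int_0^{h_0}H_h(t)\frac{dh}{h^{1+s}}.$$
The integral converges absolutely by the next step, and
$$|\mathcal E(t)-\mathcal E(0)|\lesssim_BTh_0^{(q-2)s/2-\varepsilon}.\tag{14}$$

*Step 4: coercivity.* We claim that there are $\nu>0$ and $C_1$, independent of $B$, such that
$$C_1^{-1}X(t)^2-O_B(h_0^\nu)\le\mathcal E(t)\le C_1X(t)^2+O_B(h_0^\nu).\tag{15}$$

Take $\nu=\min\{1-s,\ s(\frac12-\frac1p)\}$. Duhamel's formula gives
$$\langle u(t-h)-e^{-ih\Delta}u(t),P_{\le N}u(t)\rangle=i\int_J\langle F(u),e^{ih\Delta}u_{\rm lin}\rangle\,dt'.$$
Removing $P_{\le N}$ on the left costs $O(h)$. By (12) and Theorem 2, $\|e^{ih\Delta}u_{\rm lin}-u\|_J\lesssim_Bh^{s/2}$. So replacing $e^{ih\Delta}u_{\rm lin}$ by $u$ on the right costs $O_B(h^{s(p-1)/p+s/2})$. Taking imaginary parts and using $1-a/p=2/p$, we get
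$$H_h(t)=\sum_k\sin(h|k|^2)|\hat u(t,k)|^2+\mu\frac2p\|u\|_J^p+O_B(h^{s+\nu}).\tag{16}$$
Together with the first inequality in (12), this proves absolute convergence and the upper bound in (15).

The sum in (16) contributes to $\mathcal E$ the quantity
$$\sum_k|k|^{2s}\Phi(h_0|k|^2)|\hat u(t,k)|^2,\qquad\Phi(r)=\int_0^r\frac{\sin y}{y^{1+s}}\,dy.$$
Since $y^{-1-s}$ is strictly decreasing, $\Phi(r)\ge\Phi(2\pi)>0$ for $r\ge\pi$. Hence $\Phi(r)\gtrsim\min(r^{1-s},1)$. This proves the lower bound when $\mu=1$.

Now let $\mu=-1$. Choose smooth real functions $\chi_j$ on $M$, supported in small balls, with $\sum\chi_j^2=1$. Then
$$\|f\|_p^2\le\sum\|\chi_jf\|_p^2,\qquad\sum\|\nabla(\chi_jf)\|_2^2\le\|\nabla f\|_2^2+C\|f\|_2^2.$$
Apply (D) to each $\chi_jf$ and use Hölder's inequality in $j$. Since $m<m_*$, there is $c\in(0,1)$ such that
$$\tfrac2p\|f\|_p^p\le(1-c)\|\nabla f\|_2^2+C\qquad\text{whenever }\|f\|_2^2\le m.$$

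Apply this to the part of $u_{\rm lin}$ with $h|k|^2\le y_0$, where $y_0$ is a small constant. That part differs from $u$ by $O_B(h^{s/2})$ in $L^p(J\times M)$. Using (12), we obtain
$$\tfrac2p\|u\|_J^p\le(1-c)\sum_{h|k|^2\le y_0}h|k|^2|\hat u(t,k)|^2+O_B(h^{s+\nu}).$$
So in the lower bound $\Phi$ is replaced by
$$\widetilde\Phi(r)=\int_0^r\big(\sin y-(1-c)\,y\,1_{y\le y_0}\big)\frac{dy}{y^{1+s}}.$$
Choose $y_0$ so that $\sin y\ge(1-c/2)y$ on $[0,y_0]$ and $\int_0^{y_0}y^{-s}dy\le\Phi(2\pi)/2$. Then $\widetilde\Phi(r)\gtrsim\min(r^{1-s},1)$, and (15) follows.

*Step 5: conclusion.* By (14) and (15), for $0\le t\le t_1$,
$$X(t)^2\le C_1^2X(0)^2+O_B\big(h_0^\nu+Th_0^{(q-2)s/2-\varepsilon}\big).$$
By (10), we can fix $B$ independently of $h_0$ so that the first term is at most $B^2/8$. Then choose
$$h_0=c_B\,T^{-1/((q-2)s/2-\varepsilon)}$$
with $c_B$ small. This gives $X\le B/2$ on $[0,t_1]$, which improves the bootstrap assumption.

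By continuity and Proposition 11, the solution exists on $[0,T]$ and satisfies $X\le B$ there. By (10),
$$\sup_{0\le t\le T}\|u(t)\|_{H^s}\lesssim_BT^{\,s(1-s)/((q-2)s-2\varepsilon)}.$$
Since $q-2=\min(1,4/d)$ and $\varepsilon$ is arbitrarily small, this is the stated bound. Negative times follow from the symmetry $u(t)\mapsto\bar u(-t)$. Uniqueness and continuous dependence follow by iterating Proposition 11. ∎

## References

- [BV] P. Bégout, A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schrödinger equation, *Trans. AMS* 359 (2007).
- [B1] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *GAFA* 3 (1993).
- [B2] J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, *IMRN* (1998).
- [B3] J. Bourgain, A remark on normal forms and the "I-method" for periodic NLS, *J. Anal. Math.* 94 (2004).
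- [BD] J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds, *Amer. J. Math.* 126 (2004).
- [CK] M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001).
- [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation, *Math. Res. Lett.* 9 (2002).
- [CET] P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).
- [DFGGL] Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.
- [DPST] D. De Silva, N. Pavlović, G. Staffilani, N. Tzirakis, Global well-posedness for a periodic nonlinear Schrödinger equation in 1D and 2D, *Discrete Contin. Dyn. Syst.* 19 (2007).
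- [D1] B. Dodson, papers on global well-posedness and scattering for the mass-critical NLS: *J. AMS* 25 (2012); *Amer. J. Math.* 138 (2016); *Duke Math. J.* 165 (2016); *Adv. Math.* 285 (2015).
- [D2] B. Dodson, Global well-posedness for the mass-critical nonlinear Schrödinger equation on $\mathbb T$, arXiv:2607.02257.
- [H] Z. Hani, Global well-posedness of the cubic nonlinear Schrödinger equation on closed manifolds, arXiv:1008.2826.
- [HK1] S. Herr, B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$, *Forum Math. Pi* (2024).
- [HK2] S. Herr, B. Kwak, Global well-posedness of the cubic nonlinear Schrödinger equation on $\mathbb T^2$, *Invent. Math.* (2026).
- [IP] A. Ionescu, B. Pausader, The energy-critical defocusing NLS on $\mathbb T^3$, *Duke Math. J.* 161 (2012).
- [KV] R. Killip, M. Vişan, Nonlinear Schrödinger equations at critical regularity, *Clay Math. Proc.* 17 (2013).
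- [K] B. Kwak, Global well-posedness of the energy-critical nonlinear Schrödinger equations on $\mathbb T^d$, arXiv:2411.18163.
- [KK] B. Kwak, S. Kwon, Critical local well-posedness of the nonlinear Schrödinger equation on the torus, preprint (2024).
- [PTV] F. Planchon, N. Tzvetkov, N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, *Anal. PDE* 10 (2017).
- [Q] C. Quinn, Lossless Strichartz estimates on rectangular tori over short time intervals, arXiv:2601.09895.
- [S] R. Schippa, Improved global well-posedness for mass-critical nonlinear Schrödinger equations on tori, *J. Differential Equations* (2024).
- [SY] N. Skouloudis, J. Yu, Strichartz estimates and small-mass global well-posedness for the periodic quintic NLS in 1D, arXiv:2606.00389.
- [WX] M. Wang, Y. Xiong, Strichartz estimates on two-dimensional irrational tori, arXiv:2610.09689.
- [W] M. Weinstein, Nonlinear Schrödinger equations and sharp interpolation estimates, *Comm. Math. Phys.* 87 (1983).
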